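\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}\newcommand{\bP}{\mathbf P}\newcommand{\bT}{\mathbf T}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}\newcommand{\fX}{\mathfrak X}\newcommand{\fE}{\mathfrak E}
\newcommand{\an}{\mathrm{an}}\newcommand{\hmu}{\hat\mu}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}\DeclareMathOperator{\rk}{rk}
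\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\spe}{sp}

\title[The non-Archimedean Bogomolov inequality]{Tropical theta functions and the non-Archimedean Bogomolov inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Bogomolov inequality for semistable reflexive sheaves on every smooth proper rigid space with projective reduction over a discretely valued field of characteristic zero. The space need not be algebraic, the polarization need not lift, and the residue characteristic is arbitrary. On a $p$-adic torus, the inequality holds for every integral concave tropical theta function, including those which come from no analytic theta function. As an application, we construct a totally degenerate torus of dimension four which has nonzero Tate classes in codimension two, but on which every coherent sheaf has vanishing second Chern class and points have no finite locally free resolution.
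\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a complete, discretely valued field of characteristic zero. Consider first an analytic torus $X=\bT^\an/M'$, where $\bT$ is a split algebraic torus with character group $M$, and $M'\subset\bT(K)$ is a lattice. Its skeleton $\Sigma=N_\R/M'$ has rational periods, so it is a tropical abelian variety. It therefore carries tropical theta functions
\begin{equation*}\tag{*}
 \phi(v)=\min_{u\in M}\{b_u+\langle u,v\rangle\},\qquad b_u\in\Z\cup\{\infty\}.
\end{equation*}
When $X$ is an abelian variety, Foster, Rabinoff, Shokrieh and Soto~\cite{FRSS} showed that its theta functions tropicalize to functions of this kind. Kawaguchi and Yamaki~\cite{KY} lifted tropical theta functions in order to tropicalize $\Sigma$ faithfully. A general torus, however, has no divisors at all. The functions~(*) then play the part of K\"ahler forms on a non-algebraic complex torus, and one would like to know whether they constrain the coherent sheaves on $X$ as K\"ahler forms do.

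The question makes sense well beyond tori. Li~\cite{Li} proposed that the analogues of compact K\"ahler manifolds are the smooth proper rigid spaces with \emph{projective reduction}: those with a formal model whose special fiber carries an ample line bundle $H$. The bundle $H$ need not lift, but intersection numbers with $H$, and hence slopes of sheaves, are defined by specialization. Li proved that the identity component of the Picard variety of such a space is proper when it exists, and Hansen and Li~\cite{HaL} proved Hodge symmetry in degree one. The analogy has limits: Petrov~\cite{Pet} showed that Hodge symmetry fails in higher degree. We show that the fundamental inequality for sheaves of higher rank survives.

\begin{thmA}
Let $X$ be a smooth, connected, proper rigid space of dimension $n\geq2$ over $K$, and let $H$ be an ample line bundle on the special fiber of a formal model of $X$. Every $H$-semistable reflexive sheaf $\cE$ of rank $r$ on $X$ satisfies
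\[ \big(2r\,c_2(\cE)-(r-1)\,c_1(\cE)^2\big)\cdot H^{n-2}\geq0. \]
\end{thmA}

The precise statement, which allows more general polarizations, is Theorem~\ref{thm:bog}. The special fiber may be reducible and non-reduced, and may have any characteristic. For tori we obtain the following; see Corollary~\ref{cor:tori}.

\begin{thmB}
Let $X$ be an analytic torus of dimension at least two over a finite extension of $\Q_p$. Every tropical theta function of the form \textup{(*)} defines a notion of semistability on $X$ for which the Bogomolov inequality holds.
\end{thmB}

For projective varieties the inequality is due to Bogomolov~\cite{Bog}, and it is proved by restricting to surfaces and curves. For compact K\"ahler manifolds it follows from the existence of Hermitian--Einstein metrics~\cite{UY,BS}. Neither method is available here: $X$ may contain no curves, and there is no such existence theorem. Nor can one simply quote the inequality on the special fiber, since it fails in positive characteristic even for smooth surfaces.

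We use instead a weak inequality on the special fiber whose error term does not depend on the rank. We transfer it to $X$ by semistable reduction, and then remove the error term by taking tensor powers on $X$. Each step adapts a known idea. The weak inequality comes from the projection method of Le Potier and Simpson~\cite{Sim} and from Langer's theorem~\cite{Lan}; Koseki~\cite{Kos} proved an inequality of the same shape on smooth varieties. The reduction step is Langton's algorithm~\cite{Lgt}, and Li~\cite{Li} used semistable reduction for line bundles. For tensor powers we follow Ramanan and Ramanathan~\cite{RR}.

Our application concerns lifting from the skeleton in higher codimension. For abelian varieties this problem is closely tied to the Hodge conjecture. Kontsevich suggested looking for a counterexample among tropical Weil classes which are not classes of tropical cycles; see \cite{Zha,Bro}. For tori there is an obstruction of a different nature, which persists when the tropical cycles exist.

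\begin{thmC}
Let $F$ be the completion of $\Q_p(s)$ for the Gauss norm, and let $\ell\ne p$ be a prime. There is an analytic torus $X$ of dimension four over $F$ with the following properties.
\begin{enumerate}
\item The $\ell$-adic Tate classes of codimension two form a plane.
\item Every coherent sheaf on $X$ has $c_1=c_2=c_3=0$ in rational $\ell$-adic cohomology.
\item The structure sheaf of a point has no finite resolution by vector bundles.
\end{enumerate}
\end{thmC}

This is proved as Theorem~\ref{thm:weil}. On the skeleton, the classes in~(1) are linear combinations of products of tropical theta classes. Theorem~C is the counterpart of Voisin's theorem on complex tori of Weil type~\cite{Voi}, and the idea of testing Weil classes against the Bogomolov inequality is hers.

The torus in Theorem~C is not algebraic, and we prove nothing about the Hodge conjecture for abelian varieties; see \cite{Mar,Mil} for its present state. We also do not treat non-discrete valuations, or the case of equality in Theorem~A.

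\subsection{Notation}
We write $R$ for the valuation ring of $K$, $\varpi$ for a uniformizer, and $k$ for the residue field. The valuation is normalized so that $\varpi$ has valuation $1$. A \emph{model} of a proper rigid space $X$ is a flat, proper formal $R$-scheme $\fX$ with generic fiber $X$. Its special fiber is denoted $Y$. We use the theory of formal models \cite{BL,Lut} and of irreducible components of rigid spaces \cite{Con} freely.

Sheaves of modules are coherent. A \emph{lattice} in a sheaf $\cE$ on $X$ is an $R$-flat sheaf $\fE$ on $\fX$ with generic fiber $\cE$. We put $\fE_0=\fE/\varpi\fE$.

For tori we keep the notation of~\cite{FRSS}. Thus $N=\Hom(M,\Z)$, the character attached to $u\in M$ is $\chi^u$, and $[u',u]$ is the valuation of $t(u',u)=\chi^u(u')$ for $u'\in M'$.

\section{Hilbert functions and semistable reduction}

This section isolates three properties of the Hilbert polynomial and shows that they pass from the special fiber of a model to the generic fiber. Here the characteristic of $K$ plays no role.

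\subsection{Hilbert functions}
Let $Z$ be a proper scheme over a field, or a proper rigid space, of dimension $n\geq2$. A nonzero sheaf on $Z$ is \emph{pure} if none of its nonzero local sections has support of dimension less than $n$. Consider an assignment of integer-valued polynomials
\[ \cF\longmapsto P_\cF(t)=\sum_{i=0}^n a_i(\cF)\frac{t^{n-i}}{(n-i)!} \]
which is additive in exact sequences. Put $\hmu(\cF)=a_1(\cF)/a_0(\cF)$ when $a_0(\cF)\neq0$. We call $\cF$ \emph{semistable} if it is pure and $\hmu(\cF')\le\hmu(\cF)$ for all nonzero $\cF'\subset\cF$.

\begin{defn}
The assignment $P$ is a \emph{Hilbert function} if the following hold.
\begin{enumerate}
\item[(H1)] For $\cF\neq0$, the polynomial $P_\cF$ has degree $\dim\operatorname{Supp}\cF$ and positive leading coefficient.
\item[(H2)] The slopes $\hmu$ of the nonzero subsheaves of a pure sheaf are bounded above.
\item[(H3)] For each $\nu\in\Q$ there is a constant $C$ such that $a_2(\cF)\le C\,a_0(\cF)$ for all semistable $\cF$ with $\hmu(\cF)=\nu$.
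\end{enumerate}
\end{defn}

The point of (H3) is that $C$ does not depend on $a_0(\cF)$.

The slopes of the subsheaves of a pure sheaf $\cF$ have bounded denominators. So by (H2) there is a largest subsheaf $B$ of maximal slope, the \emph{maximal destabilizing subsheaf}. If $\cF$ is not semistable, then $\cF/B$ is pure and all its nonzero subsheaves have slope less than $\hmu(B)$.

\subsection{Projective schemes}
We use the following fact. Over any field, a slope semistable torsion-free sheaf $G$ on $\bP^n$ satisfies
\begin{equation}\label{eq:Pn}
 \ch_2(G)\le\tfrac12\rk(G)\,\mu(G)^2,
\end{equation}
where $\mu=c_1/\rk$ and classes are identified with their degrees. In characteristic zero this is Bogomolov's theorem. In characteristic $p$, such a sheaf is strongly semistable~\cite{MR}, and strongly semistable sheaves satisfy the Bogomolov inequality \cite[Theorem~3.2]{Lan}.

\begin{prop}\label{prop:proj}
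Let $H$ be an ample line bundle on a projective scheme $Z$ of dimension $n\geq2$ over a field. Then $P_\cF(t)=\chi(Z,\cF\otimes H^t)$ is a Hilbert function.
\end{prop}

\begin{proof}
Property (H1) is standard. Replacing $H$ by a power only rescales $t$. We may therefore assume that $H=f^*\cO(1)$ for a finite morphism $f\colon Z\to\bP^n$. If $\cF$ is pure, then $G=f_*\cF$ is torsion-free and has the same Hilbert polynomial, and $\hmu(\cF)-\mu(G)$ depends only on $n$. This gives (H2).

Fix a surjection $\cO(-b)^{\oplus e}\to f_*\cO_Z$ with $b\geq0$. Suppose that $\cF$ is semistable, and let $G_1,\dots,G_m$ be the Harder--Narasimhan factors of $G$, in order of decreasing slope. The $f_*\cO_Z$-submodule of $G$ generated by $G_1$ is a quotient of $G_1(-b)^{\oplus e}$, so its slope is at least $\mu(G_1)-b$. It comes from a subsheaf of $\cF$, so its slope is at most $\mu(G)$.

Dually, the quotient map $G\to G_m$ induces a nonzero $f_*\cO_Z$-linear map
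\[ G\longrightarrow\mathcal Hom(f_*\cO_Z,G_m)\subset G_m(b)^{\oplus e}. \]
Its image has slope at least $\mu(G)$ and at most $\mu(G_m)+b$.

Hence $|\mu(G_i)-\mu(G)|\le b$ for all $i$. Summing \eqref{eq:Pn} over the factors gives
\[ \ch_2(G)\le\tfrac12\rk(G)\,(|\mu(G)|+b)^2. \]
Finally, $a_0(\cF)=\rk G$, and $a_2(\cF)-\ch_2(G)$ is a fixed linear combination of $\rk G$ and $c_1(G)$. This proves (H3).
\end{proof}

\subsection{Passage to the generic fiber}
Let $X$ be a proper rigid space of dimension $n\geq2$ with model $\fX$, and let $P$ be a Hilbert function on $Y$. Every sheaf $\cE$ on $X$ has a lattice $\fE$. The class of $\fE_0$ in the Grothendieck group $G_0(Y)$ is independent of the lattice and additive in $\cE$. Moreover, the supports of $\cE$ and $\fE_0$ have the same dimension. Thus
\[ P_\cE:=P_{\fE_0} \]
is additive and satisfies (H1).

\begin{lem}\label{lem:pure}
A pure sheaf $\cE$ on $X$ has a lattice with pure reduction.
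\end{lem}

\begin{proof}
Let $\fE$ be any lattice. Suppose that $\fE_0$ has a nonzero subsheaf $T$ of dimension less than $n$. Multiplying the preimage of $T$ by $\varpi^{-1}$ gives a lattice $\fE'\supset\fE$ with $\fE'/\fE\cong T$. It is enough to show that this cannot be repeated indefinitely.

Cover $\fX$ by finitely many affine opens. By Noether normalization, each is finite over $\operatorname{Spf}A$, where $A=R\langle x_1,\dots,x_n\rangle$. On such an open, $\fE$ corresponds to a finite $A$-module $E$, which is torsion-free by purity and flatness. All the successive enlargements are torsion-free and agree with $E$ in codimension one. They therefore lie in the double dual of $E$, which is Noetherian.
\end{proof}

\begin{prop}\label{prop:langton}
A semistable sheaf $\cE$ on $X$ has a lattice with semistable reduction.
\end{prop}

\begin{proof}
We run Langton's algorithm; compare \cite[\S2.B]{HL}. Suppose that there is no such lattice, and start from a lattice $\fE^0$ with pure reduction. Given $\fE^m$, let $B^m\subset\fE^m_0$ be the maximal destabilizing subsheaf. Put $G^m=\fE_0^m/B^m$ and $\fE^{m+1}=\ker(\fE^m\to G^m)$. There is an exact sequence
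\[ 0\longrightarrow G^m\overset{\varpi}\longrightarrow\fE^{m+1}_0\longrightarrow B^m\longrightarrow0, \]
so $\fE_0^{m+1}$ is again pure. The sequence also shows that $\hmu(B^{m+1})\le\hmu(B^m)$, with strict inequality unless $B^{m+1}\cap G^m=0$.

The slopes $\hmu(B^m)$ exceed $\hmu(\cE)$ and have bounded denominators, so they are eventually constant. From then on we have injections $B^{m+1}\to B^m$ and $G^m\to G^{m+1}$. Hence $a_0(B^m)$ and $a_1(B^m)$ are eventually constant, and then $G^{m+1}/G^m$ has dimension at most $n-2$ by (H1). An increasing chain of pure sheaves which agree in codimension one is stationary, by the double dual argument of Lemma~\ref{lem:pure}. After renumbering, all the maps
\[ \varpi\colon\fE^m/\fE^{m+1}\longrightarrow\fE^{m+1}/\fE^{m+2} \]
are therefore isomorphisms.

Put $Q_m=\fE^0/\fE^m$. It follows that $\varpi^jQ_m=\fE^j/\fE^m$ for $j\le m$. Hence $Q_m$ is flat over $R/\varpi^m$, and $Q_{m+1}/\varpi^mQ_{m+1}=Q_m$. The inverse limit of the $Q_m$ is an $R$-flat coherent quotient of $\fE^0$ with reduction $G^0$. The generic fiber of its kernel is a subsheaf of $\cE$ of slope $\hmu(B^0)>\hmu(\cE)$, a contradiction.
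\end{proof}

\begin{cor}\label{cor:transfer}
The assignment $\cE\mapsto P_\cE$ is a Hilbert function on $X$.
\end{cor}

\begin{proof}
If $\cE'\subset\cE$, then $\cE'\cap\fE$ is a lattice in $\cE'$ whose reduction is a subsheaf of $\fE_0$. So (H2) follows from Lemma~\ref{lem:pure}. Property (H3) follows from Proposition~\ref{prop:langton}, with the same constant.
\end{proof}

By GAGA, these results also apply to the generic fiber of a flat proper scheme over a complete discrete valuation ring. They can thus be used twice in succession, as we do in \S\ref{sec:weil}.

\section{The Bogomolov inequality}

In this section $K$ has characteristic zero, and $X$ is smooth, connected and proper of dimension $n\geq2$. We fix a model $\fX$ and a Hilbert function on its special fiber. For a sheaf $\cE$ of rank $r$ on $X$, put
\[ \deg\cE=a_1(\cE)-r\,a_1(\cO_X). \]

\begin{defn}
The \emph{discriminant} of a reflexive sheaf $\cE$ of rank $r$ is
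\[ \Delta(\cE)=r^2a_2(\cO_X)-a_2(\mathcal End\,\cE). \]
\end{defn}

If the Hilbert function comes from an ample line bundle $H$, these are the Riemann--Roch expressions for $c_1\cdot H^{n-1}$ and $(2rc_2-(r-1)c_1^2)\cdot H^{n-2}$. This is the meaning of the intersection number in Theorem~A.

\subsection{Modifications}
A \emph{modification} is a proper morphism $\pi\colon X'\to X$, with $X'$ reduced and irreducible, which is an isomorphism over a dense Zariski open set. Since $X$ is normal, $\pi$ is an isomorphism outside a subset of $X$ of codimension at least two.

Let $\cE$ be a sheaf of rank $r$. After blowing up its $r$th Fitting ideal, its pullback modulo torsion becomes locally free. We call this its \emph{flattening}. The blow-up is an isomorphism wherever $\cE$ is locally free. On $X$, this holds outside codimension two if $\cE$ is torsion-free, and outside codimension three if $\cE$ is reflexive.

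\begin{lem}\label{lem:RR}
Let $\pi\colon X'\to X$ be a modification. Let $\xi$ be an integral combination of bundles obtained from given vector bundles on $X'$ by tensor products, duals and exterior powers. Suppose that the universal formula for $\ch(\xi)$ has no terms of degree less than $j$. Then $a_i(R\pi_*\xi)=0$ for $i<j$.
\end{lem}

\begin{proof}
Choose a model $\fX'\to\fX$ of $\pi$, with special fiber $\pi_0\colon Y'\to Y$. After admissible blow-ups of Fitting ideals, the given bundles extend to vector bundles on $\fX'$. Let $\xi_0$ be the corresponding virtual bundle on $Y'$. Derived pushforward commutes with derived reduction modulo $\varpi$, so $R\pi_*\xi$ specializes to $R\pi_{0*}\xi_0$.

The Riemann--Roch map $\tau\colon G_0(Y')_\Q\to A_*(Y')_\Q$ is an isomorphism of groups filtered by dimension, and $\tau(\xi_0)=\ch(\xi_0)\cap\tau(\cO_{Y'})$ \cite[\S18.3]{Ful}. Hence $\xi_0$ is a rational combination of sheaves of dimension at most $n-j$. The same is then true of $R\pi_{0*}\xi_0$, and we conclude by (H1).
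\end{proof}

Applying the lemma with $j=1$ to a flattening gives $a_0(\cE)=\rk(\cE)\,a_0(\cO_X)$. So a torsion-free sheaf is semistable exactly when it is semistable for the usual slope $\mu=\deg/\rk$.

For a vector bundle $\cV$ on a modification, put $\deg\cV=\deg\pi_*\cV$. Higher direct images are supported in codimension two and do not contribute to $a_1$. The lemma with $j=2$ therefore gives
\begin{equation}\label{eq:deg}
 \deg\cV=\deg\det\cV,\qquad \deg(\cL_1\otimes\cL_2)=\deg\cL_1+\deg\cL_2
\end{equation}
for line bundles $\cL_1,\cL_2$. By (H1), a nonzero map $\cL_1\to\cL_2$ forces $\deg\cL_1\le\deg\cL_2$.

\subsection{Tensor constructions}
We recall the stratification of Hesselink and Kirwan \cite{Hes}, \cite[\S\S12--13]{Kir}, in characteristic zero. Let $W$ be a representation of $G=\mathrm{GL}_r$ on which the center acts trivially. The space of lines $\bP(W)$ is a finite disjoint union of $G$-stable locally closed strata. One stratum is the locus where some homogeneous invariant of positive degree is nonzero.

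Each of the other strata $S$ comes with an integer $m>0$ and a cocharacter of $\mathrm{SL}_r$. Let $b_1>\dots>b_h$ be the weights of this cocharacter and $r_1,\dots,r_h$ their multiplicities. Let $\Pi$ be its parabolic subgroup, and let $W_{\geq m}\subset W$ be the sum of the weight spaces of weight at least $m$. Then:
\begin{enumerate}
\item[(a)] The proper map $G\times^\Pi\bP(W_{\geq m})\to\bP(W)$ has image $\overline S$ and is an isomorphism over $S$.
\item[(b)] At each point of $S\cap\bP(W_{\geq m})$, some homogeneous polynomial $f$ of positive degree on $W_{\geq m}$ is nonzero and satisfies
\[ f(gw)=\prod_i\det(g_i)^{eb_i}\,f(w)\qquad(g\in\Pi) \]
for some $e>0$. Here $g_1,\dots,g_h$ are the diagonal blocks of $g$.
\end{enumerate}
The group is split, so all these data are defined over $K$.

The argument of~\cite{RR} takes place over the function field. Our space may have no nonconstant meromorphic functions, and we use the properness in~(a) instead.

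\begin{prop}\label{prop:tensor}
Let $\cE$ be a semistable reflexive sheaf of rank $r$, with flattening $\cV$ on $\pi\colon X'\to X$. Let $\rho$ be a representation of $\mathrm{GL}_r$ which is trivial on the center, and let $\cV_\rho$ be the associated bundle. Then $\pi_*\cV_\rho$ is semistable of degree zero.
\end{prop}

\begin{proof}
The degree is zero by \eqref{eq:deg}, since $\det\rho$ is trivial. Let $\cS\subset\pi_*\cV_\rho$ have rank $d>0$. We must show that $\deg\cS\le0$.

We may replace $X'$ by further modifications. The equality $\pi_*\cV=\cE$ persists, because $\cE$ is reflexive and $\pi_*\cV$ is a torsion-free sheaf which contains $\cE$ and agrees with it in codimension one. After flattening the cokernel of $\pi^*\cS\to\cV_\rho$, the image of this map lies in a subbundle of rank $d$. Let $\cL$ be the determinant of that subbundle. Then $\deg\cS\le\deg\cL$, and $\cL$ is a line subbundle of $\cV_W$, where $W=\bigwedge^d\rho$.

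Thus $\cL$ defines a section of $\bP(\cV_W)$. Since $X'$ is irreducible, this section lies in a single stratum over a dense Zariski open set. If that is the first stratum, an invariant of some degree $c>0$ gives a nonzero map $\cL^{c}\to\cO_{X'}$. Hence $\deg\cL\le0$.

Otherwise the section lies everywhere in the bundle associated with $\overline S$, for one of the strata $S$. Pull back the map in~(a) along the section, and replace $X'$ by the irreducible component which dominates it. This is again a modification. Now $\cV$ has a filtration by subbundles $0=\cV_0\subset\dots\subset\cV_h=\cV$, with quotients of ranks $r_i$, and $\cL$ lies in the subbundle associated with $W_{\geq m}$. By~(b) there is a nonzero map
\[ \cL^{c}\longrightarrow\bigotimes_i\det(\cV_i/\cV_{i-1})^{eb_i} \]
with $c,e>0$. Since $\sum b_ir_i=0$, summation by parts gives
\[ c\deg\cL\le e\sum_{i<h}(b_i-b_{i+1})\big(\deg\cV_i-\mu(\cE)\rk\cV_i\big). \]
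Each term is at most zero, because $\pi_*\cV_i$ is a subsheaf of $\cE$.
\end{proof}

\subsection{The inequality}

\begin{thm}[The Bogomolov inequality]\label{thm:bog}
Let $X$ be a smooth, connected, proper rigid space of dimension $n\geq2$ over a complete discretely valued field of characteristic zero. Fix a Hilbert function on the special fiber of a model, for example that of an ample line bundle. Then $\Delta(\cE)\geq0$ for every semistable reflexive sheaf $\cE$ on $X$.
\end{thm}

\begin{proof}
Let $r=\rk\cE$, and let $\cV$ be the flattening of $\cE$ on $\pi\colon X'\to X$. Put
\[ \cE_m=\pi_*\big((\mathcal End\,\cV)^{\otimes m}\big). \]
By Proposition~\ref{prop:tensor}, each $\cE_m$ is semistable with $\hmu(\cE_m)=\hmu(\cO_X)$. By Corollary~\ref{cor:transfer} there is a constant $C$, independent of $m$, such that
\[ a_2(\cE_m)\le C\,r^{2m}a_0(\cO_X). \]

Now $\pi$ is an isomorphism outside codimension three. So in computing $a_2$ we may replace $\pi_*$ by $R\pi_*$, and $\cE_1$ by $\mathcal End\,\cE$. Write $[\mathcal End\,\cV]=r^2+\xi$. Then $a_2(R\pi_*\xi)=-\Delta(\cE)$. The Chern character of $\xi$ begins in degree two, so $a_2(R\pi_*\xi^j)=0$ for $j\geq2$ by Lemma~\ref{lem:RR}. Expanding $(r^2+\xi)^m$ gives
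\[ a_2(\cE_m)=r^{2m}a_2(\cO_X)-m\,r^{2m-2}\Delta(\cE). \]
Hence $-m\Delta(\cE)$ is bounded above as $m\to\infty$, and $\Delta(\cE)\geq0$.
\end{proof}

The theorem gives an obstruction to formal lifting which does not require the lift to be algebraizable.

\begin{cor}
Let $(Y,H)$ be a smooth, connected, polarized variety of dimension $n\geq2$ in characteristic $p$. Let $\cF$ be a slope semistable vector bundle on $Y$ which violates the Bogomolov inequality. Then $(Y,\cF)$ has no flat formal lift to a complete discrete valuation ring of characteristic zero, however ramified.
\end{cor}

\begin{proof}
The generic fiber of a lift is semistable, because its subsheaves specialize to subsheaves of $\cF$. It has the same discriminant as $\cF$.
\end{proof}

\section{Tropical theta functions as polarizations}\label{sec:theta}

We return to a torus $X=\bT^\an/M'$, and attach a model to a tropical theta function by Mumford's construction~\cite{Mum}. We do not assume Riemann's period relations on $X$, so we have to keep track of their failure.

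Let $\phi$ be a tropical theta function of the form~(*). By \cite[\S2]{FRSS}, this means that
\begin{equation}\label{eq:law}
 \phi(v)=\phi(v+u')+c(u')+\langle\lambda(u'),v\rangle\qquad(u'\in M').
\end{equation}
Here $\lambda\colon M'\to M$ is a homomorphism for which $[\,\cdot\,,\lambda(\cdot)]$ is symmetric and positive definite, and $c\colon M'\to\Z$ satisfies
\[ c(u_1'+u_2')-c(u_1')-c(u_2')=[u_1',\lambda(u_2')]. \]

The domains of linearity of $\phi$ form an $M'$-periodic decomposition of $N_\R$ into rational polytopes. This decomposition defines a toric formal model $\widetilde\fX$ of $\bT^\an$, on which $M'$ acts freely. Let $\cL_\phi$ be the line bundle on $\widetilde\fX$ which is generated by $\varpi^{b_u}\chi^u$ over the polytope where $\phi=b_u+\langle u,\cdot\rangle$. Since $\phi$ is strictly concave with respect to the decomposition, $\cL_\phi$ is ample on each component of the special fiber.

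By \eqref{eq:law}, multiplication by $Z_{u'}=\varpi^{c(u')}\chi^{\lambda(u')}$ identifies the translate $T_{u'}^*\cL_\phi$ with $\cL_\phi$. These identifications satisfy the cocycle condition up to a constant unit:
\begin{equation}\label{eq:defect}
 \frac{Z_{u_1'}\cdot T_{u_1'}^*Z_{u_2'}}{Z_{u_1'+u_2'}}
 =t(u_1',\lambda(u_2'))\,\varpi^{-[u_1',\lambda(u_2')]}\in R^\times.
\end{equation}

\begin{cor}\label{cor:tori}
Suppose that $K$ is a finite extension of $\Q_p$. Then $\fX=\widetilde\fX/M'$ is a model of $X$, and a power of $\cL_\phi$ descends to an ample line bundle $H_\phi$ on its special fiber. If $\dim X\geq2$, every $H_\phi$-semistable reflexive sheaf on $X$ has nonnegative discriminant.
\end{cor}

\begin{proof}
Replace $\phi$ by $(\#k-1)\phi$. The units \eqref{eq:defect} are then congruent to $1$ modulo $\varpi$, so the reduction of $\cL_\phi$ is $M'$-linearized. For large $m$, the quotient $\widetilde\fX/mM'$ is obtained by gluing open charts. It is proper, and $\cL_\phi$ induces an ample line bundle on its special fiber. Hence its quotient by the free action of the finite group $M'/mM'$ exists, and the ample bundle descends. Now apply Theorem~\ref{thm:bog}.
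\end{proof}

\section{Application to Tate classes on tori}\label{sec:weil}

We now construct the torus of Theorem~C. Its model will carry ten independent tropical theta functions, and we will apply the Bogomolov inequality to all their positive combinations.

\subsection{A torus of Weil type}
Let $N=\Z^4$, with coordinates $x_1,\dots,x_4$, and put $x_0=0$. The ten forms $(x_i-x_j)^2$, for $0\le i<j\le4$, are a basis of the space of quadratic forms on $N_\Q$. For a tuple $a=(a_{ij})$ of positive integers, put
\[ Q_a=\sum a_{ij}(x_i-x_j)^2. \]
We use the same letter for the associated bilinear form.

The $\mathrm{GL}_4(\Q)$-orbit of the standard form is dense among positive definite forms. So there are a tuple $a^0$ and an element $J\in\End(N_\Q)$ which preserves $Q_{a^0}$ and satisfies $J^2=-1$. Choose $B_1,\dots,B_8\in\End(N)$ spanning the commutant of $J$. Choose polynomials $z_1,\dots,z_8\in1+s\Z[s]$ whose reductions modulo $p$ are distinct and irreducible.

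Let $F$ be the completion of $\Q_p(s)$ for the Gauss norm. For $\nu\in N$ and $z\in F^\times$, write $z^\nu\in\bT(F)$ for the value of the cocharacter $\nu$ at $z$. Embed $M'=3N$ in $\bT(F)$ by
\[ u'\longmapsto p^{u'}\prod_{j=1}^8z_j^{B_ju'}, \]
and let $X=\bT^\an/M'$. Its skeleton is $\R^4/3\Z^4$.

\subsection{Tate classes}
Write $H^*(X)$ for geometric \'etale cohomology with coefficients in $\Q_\ell$. It is the exterior algebra on the dual of the rational Tate module $V$. Compatible $\ell$-power roots of $p$ and of the $z_j$ give a splitting
\[ V=N_{\Q_\ell}(1)\oplus M'_{\Q_\ell}. \]
Over $\overline\Q_\ell$, let $N_\pm$ and $V_\pm$ be the eigenspaces of $J$, of dimensions two and four. Let $w_\pm$ generate $\bigwedge^4V_\pm^*$. A \emph{Tate class} is an element of $H^{2j}(X)(j)$ fixed by an open subgroup of $\operatorname{Gal}(\overline F/F)$.

\begin{lem}\label{lem:tate}
There are no nonzero Tate classes in degrees $2$ and $6$. Those of degree $4$ are fixed by the whole Galois group, and they form a plane with basis $w_+,w_-$ over $\overline\Q_\ell$.
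\end{lem}

\begin{proof}
The elements $p,z_1,\dots,z_8$ are independent modulo $\ell$th powers in $F(\mu_{\ell^\infty})$. This is seen from the valuation and from the divisors of the reductions of the $z_j$. By Kummer theory, the Lie algebra of the Galois image consists of all matrices
\[ \begin{pmatrix}y&B\\0&0\end{pmatrix},\qquad y\in\Q_\ell,\quad BJ=JB. \]

A Tate class therefore has equal degree in the two summands of $V^*$, and it is killed by $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. It is thus a highest weight vector of weight zero for $\mathfrak{sl}_2$, so it is also killed by $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. Bracketing twice with this last matrix turns the upper block $B$ into a nonzero multiple of the lower block $B$. The upper and lower blocks generate $\mathfrak{sl}(V_+)\oplus\mathfrak{sl}(V_-)$, whose invariants in $\bigwedge V^*$ are spanned by $1$, $w_+$, $w_-$ and $w_+w_-$.

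Conversely, the Galois group acts on $\det V_\pm$ by the square of the cyclotomic character.
\end{proof}

We regard a bilinear form $Q$ on $N_\Q$ as a pairing between the two summands of $V$, and hence as a class $\theta_Q\in H^2(X)(1)$. If $Q$ has kernel $N_\mp$, then $\theta_Q^2$ is a nonzero multiple of $w_\pm$. So the Tate classes of degree four are linear combinations of products of the classes $\theta_{Q_a}$, as asserted in the introduction.

\begin{lem}\label{lem:sign}
Fix an isomorphism $\int\colon H^8(X)(4)\to\Q_\ell$, and let $w$ be a Tate class of degree four. If $\int w\,\theta_{Q_a}^2$ is a nonnegative rational number for every $a$, then $w=0$.
\end{lem}

\begin{proof}
Write $w=c_+w_++c_-w_-$. After rescaling $w_\pm$, we have
\[ \beta(Q):=\int w\,\theta_Q^2=c_+\det(Q|_{N_-})+c_-\det(Q|_{N_+}). \]
Both $N_+$ and $N_-$ are isotropic for $Q_{a^0}$, so $\beta(Q+mQ_{a^0})=\beta(Q)$ for all $m$. If $Q$ is rational and $m$ is large, then $Q+mQ_{a^0}$ is a positive rational multiple of some $Q_a$. Hence $\beta(Q)$ is a nonnegative rational number for every rational symmetric $Q$.

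Pulling $Q$ back by $1+J$ multiplies both determinants by $(1\pm i)^4=-4$. So $\beta=0$. The two determinants are linearly independent functions of $Q$, and therefore $c_+=c_-=0$.
\end{proof}

\subsection{The model and its Riemann--Roch formula}
Let $\psi\colon\R\to\R$ be the piecewise linear interpolation of $x\mapsto x^2$ on $\Z$. The function
\[ \phi_a=-\sum a_{ij}\,\psi(x_i-x_j) \]
is a tropical theta function of the form~(*), with $c=Q_a$ and $\lambda=2Q_a$. Its domains of linearity do not depend on $a$. They are the unimodular simplices cut out by the hyperplanes $x_i-x_j\in\Z$. The closed star of each vertex is disjoint from its nontrivial $M'$-translates, so the quotient by $M'$ in \S\ref{sec:theta} is obtained by gluing charts.

The $z_j$ are units in $\Z_p[[s]]$, so we can perform that construction over $\Z_p[[s]]$, with the $p$-adic topology. Reducing modulo $p$ gives a flat proper scheme $\cY$ over $\F_p[[s]]$. Let $Y$ be its generic fiber and $Z$ its closed fiber. Both have simple normal crossings. Their closed strata $Y_\sigma$ and $Z_\sigma$ are smooth projective toric varieties, indexed by the simplices $\sigma$ modulo $M'$.

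Let $R$ be the $p$-adic completion of $\Z_p[[s]][1/s]$, and let $K=R[1/p]$. This field contains $F$, and its residue field is $k=\F_p((s))$. Over $R$ we obtain a regular model $\fX$ of $X_K$, with special fiber $Y$.

The units \eqref{eq:defect} lie in the group $D=1+s\Z_p[[s]]$, so they become trivial on $Z$. Hence $\cL_{\phi_a}$ descends to an ample line bundle $H_a$ on $Z$. By Proposition~\ref{prop:proj} and two applications of Corollary~\ref{cor:transfer}, $H_a$ defines Hilbert functions on $Z$, on $Y$ and on $X_K$. We denote all three by $P^a$.

We use the $\ell$-adic Chern character of perfect complexes. It is induced by the universal Chern classes of the general linear groups, as in~\cite{Gil}, and it commutes with pullback between the \'etale sites of the schemes, formal schemes and rigid spaces above. There is a specialization homomorphism of rings
\[ \spe\colon H^*(Y)\longrightarrow H^*(X), \]
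where cohomology is again geometric~\cite{Ber}. A lattice $\fE$ in a sheaf $\cE$ on $X_K$ is perfect, because $\fX$ is regular. So $\fE_0$ is perfect on $Y$, and $\ch(\cE)=\spe\ch(\fE_0)$.

\begin{prop}\label{prop:HRR}
For every sheaf $\cE$ on $X_K$, the classes $\ch_j(\cE)$ are Tate classes. Moreover,
\[ P^a_\cE(t)=\int\ch(\cE)\,e^{t\eta_a}\td. \]
Here the isomorphism $\int\colon H^8(X)(4)\to\Q_\ell$ and the even class $\td=1+\cdots$ depend on neither $\cE$ nor $a$. The class $\eta_a$ is congruent to $\pm2\theta_{Q_a}$ modulo $\bigwedge^2(M'_{\Q_\ell})^*$.
\end{prop}

\begin{proof}
The model $\fX$ descends to the valuation ring of $F$. So $Y$ descends to $\F_p(s)$, and $\spe$ is equivariant for the Galois group of $F$. The perfect complex $\fE_0$ is defined over a finitely generated extension of $\F_p(s)$. Its Chern character is therefore fixed by an open subgroup of the Galois group of $\F_p(s)$. This proves the first assertion.

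By \eqref{eq:defect}, the line bundle $\cL_{\phi_a}$ descends to a torsor under $\mathbf G_m/D$ on the formal scheme over $\Z_p[[s]]$. The group $D$ and its image modulo $p$ are uniquely $\ell$-divisible, so there are Kummer sequences
\[ 1\longrightarrow\mu_{\ell^m}\longrightarrow\mathbf G_m/D\longrightarrow\mathbf G_m/D\longrightarrow1. \]
These give compatible classes $\eta_a$ of degree two on $Z$, $Y$ and $X$, and on $Z$ the class is $c_1(H_a)$. On $X$ the torsor is given by the cocycle $u'\mapsto Z_{u'}$. In the spectral sequence of the covering $\bT^\an\to X$, the class $\eta_a$ thus vanishes in $H^2(\bT^\an)$. Its image in $H^1(M',H^1(\bT^\an)(1))=\Hom(M',M)\otimes\Q_\ell$ is $\pm\lambda$. This is the stated congruence.

The strata of $\cY$ are smooth and proper over $\F_p[[s]]$, so $H^*(Z)\cong H^*(Y)$ by Mayer--Vietoris. On each stratum, $H_a$ lifts to the restriction of $\cL_{\phi_a}$. We have $[\cO_Y]=\sum_\sigma(-1)^{\dim\sigma}[\cO_{Y_\sigma}]$, so Hirzebruch--Riemann--Roch on the strata gives
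\[ P^a_\cE(t)=\sum_\sigma(-1)^{\dim\sigma}\int_{Y_\sigma}\ch(\fE_0)\,e^{t\eta_a}\td(Y_\sigma). \]
The scheme $Z$ is a projective local complete intersection. By \cite[Corollary~18.3.1]{Ful},
\[ \sum_\sigma(-1)^{\dim\sigma}\td(Z_\sigma)\cap[Z_\sigma]=\tau(\cO_Z)=\td(T_Z)\cap[Z], \]
where $T_Z$ is the virtual tangent bundle. Hence $P^a_\cE(t)$ is the value of $\ch(\fE_0)e^{t\eta_a}\td(T_Z)$ on the fundamental class $[Y]$.

It remains to see that evaluation on $[Y]$ factors through $\spe$. The space $H^8(Y)$ has one basis vector for each component of $Y$. Translations by the points $p^\nu$, for $\nu\in N$, permute the components transitively and act trivially on $H^8(X)$. So in degree eight, $\spe$ is a multiple of evaluation on $[Y]$. The multiple is nonzero, because $\eta_a^4\ne0$ on $X$. This defines $\int$, and we put $\td=\spe\td(T_Z)$.
\end{proof}

\subsection{Chern classes of coherent sheaves}

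\begin{thm}\label{thm:weil}
The Galois invariants in $H^4(X)(2)$ form a plane. Every coherent sheaf $\cE$ on $X$, or on $X_K$, satisfies
\[ \ch_1(\cE)=\ch_2(\cE)=\ch_3(\cE)=0. \]
If $\cE$ is locally free, then $\ch_4(\cE)=0$ as well. The structure sheaf of a point has no finite locally free resolution.
\end{thm}

\begin{proof}
The first assertion is Lemma~\ref{lem:tate}. For the others we may work on $X_K$. By that lemma and Proposition~\ref{prop:HRR}, every sheaf has $\ch_1=\ch_3=0$. Note also that $w\eta_a^2=4w\theta_{Q_a}^2$ for a Tate class $w$ of degree four, since $w$ has degree two in the four-dimensional space $(M'_{\Q_\ell})^*$.

Suppose that $\cE$ has rank zero. Then $P_\cE^a$ has degree at most two, and its coefficient of $t^2$ is $\frac12\int\ch_2(\cE)\eta_a^2$. This number is nonnegative by (H1). Hence $\ch_2(\cE)=0$ by Lemma~\ref{lem:sign}.

Suppose next that $\cE$ is reflexive of rank $r>0$. All sheaves have $\ch_1=0$, hence degree zero, so $\cE$ is semistable for every $P^a$. The sheaf $\mathcal End\,\cE$ agrees with $R\mathcal Hom(\cE,\cE)$ outside codimension three. Theorem~\ref{thm:bog} therefore gives
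\[ 0\le\Delta(\cE)=-2r\int\ch_2(\cE)\,\eta_a^2 \]
for every $a$. By Lemma~\ref{lem:sign}, $\ch_2(\cE)=0$. For an arbitrary sheaf, the kernel and cokernel of $\cE\to\cE^{**}$ have rank zero, so again $\ch_2(\cE)=0$.

Now let $\cE$ be locally free of rank $r$, and put $x=\int\ch_4(\cE)\in\Q$. The pullback of $\cE$ under multiplication by $m$ is semistable, with Hilbert polynomial $rP^a_{\cO}+m^8x$. Applying Proposition~\ref{prop:langton} twice gives a semistable sheaf on $Z$ with the same polynomial. By Langer's theorem \cite[Theorem~4.4]{Lan}, the semistable sheaves on a projective scheme with $a_0$ and $a_1$ fixed, and with the other $a_i$ bounded below, form a bounded family. Such a family has only finitely many Hilbert polynomials. Hence $x\le0$.

The same inequality holds for the full exterior algebra $\bigwedge\cE$. The coefficient of $y^4$ in $\log(1+e^y)$ is $-1/192$, and $\ch_j(\cE)=0$ for $j=1,2,3$. So the splitting principle gives
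\[ \textstyle\ch_4(\bigwedge\cE)=-2^{r-3}\ch_4(\cE). \]
Hence $x\geq0$, and so $x=0$.

The Hilbert polynomial of every vector bundle is therefore a multiple of $P^a_\cO$. The Hilbert polynomial of a point is a nonzero constant, so a point has no finite locally free resolution.
\end{proof}

\begin{thebibliography}{FRSS}

\bibitem[BS]{BS} S.~Bando and Y.-T.~Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in Geometry and analysis on complex manifolds, World Scientific, 1994.

\bibitem[Ber]{Ber} V.~Berkovich, \emph{Vanishing cycles for formal schemes}, Invent. Math. \textbf{115} (1994).

\bibitem[Bog]{Bog} F.~Bogomolov, \emph{Holomorphic tensors and vector bundles on projective varieties}, Math. USSR Izv. \textbf{13} (1979).

\bibitem[BL]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Formal and rigid geometry I, II}, Math. Ann. \textbf{295}, \textbf{296} (1993).

\bibitem[Bro]{Bro} P.~Brosnan, \emph{Discriminants of Hermitian forms, maximal degenerations and Kontsevich's tropical approach to the Hodge conjecture}, arXiv:2609.14169.

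\bibitem[Con]{Con} B.~Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem[FRSS]{FRSS} T.~Foster, J.~Rabinoff, F.~Shokrieh and A.~Soto, \emph{Non-Archimedean and tropical theta functions}, Math. Ann. \textbf{372} (2018).

\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Gil]{Gil} H.~Gillet, \emph{Riemann--Roch theorems for higher algebraic $K$-theory}, Adv. Math. \textbf{40} (1981).

\bibitem[HaL]{HaL} D.~Hansen and S.~Li, \emph{Line bundles on rigid varieties and Hodge symmetry}, Math. Z. \textbf{296} (2020).

\bibitem[Hes]{Hes} W.~Hesselink, \emph{Desingularizations of varieties of nullforms}, Invent. Math. \textbf{55} (1979).

\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[KY]{KY} S.~Kawaguchi and K.~Yamaki, \emph{Effective faithful embeddings and tropicalizations for abelian varieties}, arXiv:2412.18192.

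\bibitem[Kir]{Kir} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem[Kos]{Kos} N.~Koseki, \emph{On the Bogomolov--Gieseker inequality in positive characteristic}, Int. Math. Res. Not. (2023).

\bibitem[Lan]{Lan} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).

\bibitem[Lgt]{Lgt} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975).

\bibitem[Li]{Li} S.~Li, \emph{On rigid varieties with projective reduction}, J. Algebraic Geom. \textbf{29} (2020).

\bibitem[L\"ut]{Lut} W.~L\"utkebohmert, \emph{Formal-algebraic and rigid-analytic geometry}, Math. Ann. \textbf{286} (1990).

\bibitem[Mar]{Mar} E.~Markman, \emph{Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds}, preprint, 2025.

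\bibitem[MR]{MR} V.~Mehta and A.~Ramanathan, \emph{Homogeneous bundles in characteristic $p$}, in Algebraic geometry: open problems, Lecture Notes in Math. 997, Springer, 1983.

\bibitem[Mil]{Mil} J.~S.~Milne, \emph{On the Hodge, Tate, and standard conjectures for abelian varieties}, arXiv:2612.32557.

\bibitem[Mum]{Mum} D.~Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. \textbf{24} (1972).

\bibitem[Pet]{Pet} A.~Petrov, \emph{Rigid-analytic varieties with projective reduction violating Hodge symmetry}, Compos. Math. \textbf{157} (2021).

\bibitem[RR]{RR} S.~Ramanan and A.~Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. \textbf{36} (1984).

\bibitem[Sim]{Sim} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES \textbf{79} (1994).

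\bibitem[UY]{UY} K.~Uhlenbeck and S.-T.~Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. \textbf{39} (1986).

\bibitem[Voi]{Voi} C.~Voisin, \emph{A counterexample to the Hodge conjecture extended to K\"ahler varieties}, Int. Math. Res. Not. (2002).

\bibitem[Zha]{Zha} I.~Zharkov, \emph{Tropical abelian varieties, Weil classes and the Hodge conjecture}, preprint, 2020.

\end{thebibliography}

\end{document}
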